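\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{thm-restate}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=1in]{geometry}

\def\eps{\varepsilon}
\def\B{\{0,1\}}
\def\hf{\hat f}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\AC{\mathrm{AC}^0}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\sz}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\mass}{mass}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Level-two Fourier bounds for low-degree polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

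\begin{abstract}
We consider functions $f\colon\B^n\to\B$ computed by polynomials of degree $d$ over $\F_2$, or over any other field, and show that
\[
  \sum_{S\subseteq[n]:\abs S=2}\abs{\hf_S}=O(d^3\log d\log n).
\]
Chattopadhyay, Hatami, Lovett and Tal conjectured the bound $O(d^2)$ over $\F_2$. The best bounds known were $2^{O(d)}$ and $O(d^2\sqrt n)$. Ours is polynomial in $d$ whenever $d\ge\log n$, the range that motivated the conjecture.

It follows that polynomial-size $\AC[p]$ circuits have polylogarithmic level-two Fourier weight. This determines their advantage on Forrelation up to polylogarithmic factors.

The proof replaces acceptance probabilities by weighted Hilbert functions. Its main ingredient is an inequality that bounds the total interaction between pairs of variables in a filtered module.
\end{abstract}

\section{Introduction}

This paper is about Boolean functions of low degree over a field. We begin with the two definitions needed for our result.

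\begin{definition}[Degree]
A function $f\colon\B^n\to\B$ has \emph{degree at most $d$ over a field $\F$} if some polynomial in $\F[x_1,\ldots,x_n]$ of total degree at most $d$ agrees with $f$ on $\B^n$.
\end{definition}

Whatever the field, we can also view $f$ as real-valued and expand it as $f=\sum_S\hf_S\chi_S$, where $\chi_S=(-1)^{\sum_{i\in S}x_i}$. We follow the notation of Lee~\cite{Lee19}.

\begin{definition}[Fourier weight]
The \emph{level-$k$ Fourier weight of $f$ in $L_1$-norm} is $W_{1,k}[f]:=\sum_{\abs S=k}\abs{\hf_S}$.
\end{definition}

The second level has a special role. For a class closed under restrictions, a bound on $W_{1,2}$ alone yields a pseudorandom generator~\cite{CHLT19} and a lower bound for the Forrelation problem~\cite{RT22}. Chattopadhyay, Hatami, Lovett and Tal~\cite{CHLT19} proved $W_{1,1}[f]=O(d)$ for degree $d$ over $\F_2$, and conjectured that
\[
  W_{1,2}[f]=O(d^2).
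\]
The conjecture has been studied for restricted polynomials. Lee~\cite{Lee19} derived it for read-once polynomials from his bounds for product tests. Later work treats symmetric, bounded-read and other structured polynomials~\cite{BIJ21}, and quadratics~\cite{BSVZ24}. Viola~\cite{Vio21} showed that it implies new correlation bounds. A related conjecture of his on Majority was recently proved in~\cite{BDL26}.

For arbitrary polynomials two bounds were known. The first is $2^{O(d)}$, over $\F_2$~\cite{CHHL19}. It is trivial once $d\ge\log n$. The second comes from the recent exponential correlation bounds of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola~\cite{CHL26}. They show that $\abs{\sum_{\abs S=k}\hf_S}\le O(d)^k$ over every field, with the absolute value \emph{outside} the sum. Negating variables and applying Khintchine's inequality then gives $W_{1,2}[f]=O(d^2\sqrt n)$. The factor $\sqrt n$ cannot be removed using this information alone, because bounded real quadratics satisfy the same inequalities and can have $W_{1,2}=\Omega(\sqrt n)$.

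We replace this $\sqrt n$ by $\log n$, at the price of a factor $d\log d$.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
Let $n,d\ge2$, and let $f\colon\B^n\to\B$ have degree at most $d$ over some field. Then
\[
  W_{1,2}[f]=O(d^3\log d\log n).
\]
The implied constant does not depend on the field.
\end{restatable}

Theorem~\ref{thm:main} does not give the conjecture in its exact form. It misses $O(d^2)$ by a factor $d\log d\log n$, and it says nothing about levels above two. For $d\ge(\log n)^{\Omega(1)}$ it gives $W_{1,2}[f]=d^{O(1)}$, where the earlier bounds were exponential in $d$ or polynomial in $n$.

We turn to its consequences.

\paragraph{Circuits with modular gates.}
Tal~\cite{Tal17} proved that polynomial-size $\AC$ circuits have polylogarithmic Fourier weight at every constant level. At level two, this remains true when $\mathrm{MOD}_p$ gates are added.

\begin{restatable}{corollary}{circuitcor}\label{cor:circuit}
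Fix a prime $p$ and a depth $h$. If $f\colon\B^n\to\B$ is computed by an $\AC[p]$ circuit of depth $h$ and size $S\ge n$, then $W_{1,2}[f]=O(\log S)^{3h+2}$.
\end{restatable}

The generator of~\cite{CHLT19} therefore works unconditionally for these circuits. Its seed is longer than that of the generator in~\cite{CHL26}, so we do not pursue it.

\paragraph{Correlated coins and Forrelation.}
In the coin problem all input bits share one small bias. A level-two bound also handles biases that are large but random, and only weakly correlated.

\begin{restatable}{corollary}{gausscor}\label{cor:gauss}
Let $Z$ be a centered Gaussian vector in $\R^n$ with $\abs{\E[Z_iZ_j]}\le\delta$ for all $i\ne j$. Given $Z$, let $X_1,\ldots,X_n$ be independent bits with $\E[(-1)^{X_i}]=\frac12\sin Z_i$. Then $\abs{\E[f(X)]-\E[f]}$ is at most $O(\delta d^3\log d\log n)$ for $f$ as in Theorem~\ref{thm:main}, and at most $\delta\cdot O(\log S)^{3h+2}$ for $f$ as in Corollary~\ref{cor:circuit}.
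\end{restatable}

For a suitable $Z$ with $\delta=O(1/\sqrt n)$, one quantum query distinguishes $X$ from uniform with constant advantage (Section~\ref{sec:apps}). Polynomial-size $\AC[p]$ circuits achieve only $(\log n)^{O(1)}/\sqrt n$. This matches the bound of Raz and Tal~\cite{RT22} for $\AC$, and is tight up to the polylogarithmic factor.

\subsection{Techniques}

\subsubsection{From probabilities to dimensions}
Let $F_k$ be the space of polynomials of degree at most $k$. As in Smolensky's work~\cite{Smo93}, we study the Hilbert function $k\mapsto\dim(fF_k)$. Weighting it by $e^{-\eps k}$ gives a number $H_\eps(f)$ that is within $O(\eps d)$ of $\E[f]$.

The coefficient $\hf_{\{i,j\}}$ is an alternating sum of four acceptance probabilities, one for each way of fixing $x_i$ and $x_j$. We replace these probabilities by $H_\eps$. The literals $x_i$ and $1-x_i$ have the same leading term up to sign, so most of the alternating sum now cancels. What is left is bounded by dimensions of certain quotient spaces, which we call \emph{defects}. Defects are nonnegative, and this is what lets us move the absolute value inside the sum.

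\subsubsection{Bounding the defects}
The space $fF_k$ is spanned by $f$ times monomials, and it is also contained in $F_{k+d}$. Modulo terms of low degree, the first fact says that its vectors are divisible by at least $k-O(d)$ variables on average. The second says that they are divisible by at most $k+O(d)$. The Harder--Narasimhan filtration~\cite{HN75} turns these two bounds into a bound on pairs of variables, in the spirit of Bogomolov's inequality for semistable bundles~\cite{Bog79}. The total defect is then at most a small error plus the derivative, in $\eps$, of a bounded function. On average over an interval $[\eps,1.2\eps]$ it is $O(d^2/\eps)$.

\subsubsection{Sending $\eps$ to zero}
This estimate is good for $\eps\approx1/d$, but we need $\eps$ polynomially small in $n$. We therefore bound the \emph{change} in the alternating sums when $\eps$ shrinks by a constant factor.

Split the variables at random into two classes, and form a Hilbert function with parameter $\eps_1$ on the first class and $\eps_2$ on the second. View multiplication by $f$ as a matrix over the first class of variables. It is a banded triangular idempotent, so it can be diagonalized by a few conjugations of low degree. Diagonalizing amounts to fixing the second class. A conjugation changes the alternating sums by only $O(\eps d)$ times the defect, which cancels the factor $1/\eps$ above.

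So the two-parameter quantity is close to the one-parameter quantity at $\eps_1$. By symmetry it is also close to the one at $\eps_2$. We repeat this over $O(\log n)$ scales.

\paragraph{Organization.}
Section~\ref{sec:fourier} derives Theorem~\ref{thm:main} from the defect inequality (Lemma~\ref{lem:defect}). Section~\ref{sec:apps} proves the two corollaries. Section~\ref{sec:defect} proves the defect inequality.

\section{Fourier spectrum of polynomials}\label{sec:fourier}

Our goal in this section is the main theorem.

\mainthm*

Fix the field $\F$. Let $R$ be the ring of functions $\B^n\to\F$, and let $F_k\subseteq R$ consist of those of degree at most $k$, with $F_k=0$ for $k<0$. A \emph{literal} is a function $x_i$ or $1-x_i$. The letters $x,y$ without subscripts denote literals of two different variables, and $\bar x:=1-x$.

If a quantity $\Psi(x,y)$ depends on two literals, we write
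\[
  \Delta_{ij}\Psi:=\Psi(x_i,x_j)-\Psi(\bar x_i,x_j)-\Psi(x_i,\bar x_j)+\Psi(\bar x_i,\bar x_j).
\]
This vanishes when $\Psi$ is unaffected by negating one of its two arguments. Let $f_{xy}$ be the restriction of $f$ to $x=y=1$, a function of the other $n-2$ variables. Then $\Delta_{ij}\E[f_{xy}]=4\hf_{\{i,j\}}$.

\subsection{Modules and their defects}

A \emph{module} $M$ is a sequence of $\F$-vector spaces $(M_k)_{k\in\Z}$, together with linear maps $x\colon M_k\to M_{k+1}$ for each literal $x$. These maps commute and satisfy $x\bar x=0$. We require the dimensions to be bounded, and to be zero for very negative $k$. Submodules, quotients, sums, intersections, kernels and images are taken level by level. For example, $(xU)_k=xU_{k-1}$.

Given $\eps>0$, put
\[
  \theta:=e^{-\eps},\qquad q:=\frac{\theta}{1+\theta},\qquad \omega_k:=\frac{\theta^k}{(1+\theta)^n},\qquad \sz M:=\sum_k\omega_k\dim M_k .
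\]
We call $\sz M$ the \emph{size} of $M$, and measure codimensions by size as well. Note that $\sum_k\binom nk\omega_k=1$. By rank--nullity, every submodule $U$ satisfies
\begin{equation}\label{eq:rank}
  \sz{xU}=\theta\bigl(\sz U-\sz{U\cap\ker x}\bigr).
\end{equation}

\begin{definition}[Defect]
For a module $M$, let $I_x:=xM$ and $K_x:=\ker\bar x$, so that $I_x\subseteq K_x$. Define the nonnegative numbers
\[
  \sigma_{xy}:=\sz{\ker\bar x\bar y}-\sz{K_x+K_y},\qquad
  \nu_{xy}:=\sz{K_x\cap K_y}-\sz{yK_x+xK_y}.
\]
The \emph{defect} of $M$ is $\df(M):=\sum_{i\ne j}\E_{x,y}[\sigma_{xy}+\nu_{xy}]$, where $x$ and $y$ are independent uniform literals of the $i$th and $j$th variables.
\end{definition}

Let $B$ be a finite set with integer \emph{shifts} $s(b)$, $b\in B$. Let $A:=R^B$ with standard basis $(e_b)$, and put $A_k:=\bigoplus_bF_{k-s(b)}e_b$. A \emph{filtration} is an increasing sequence of subspaces $L_k\subseteq A$, zero for very negative $k$, with $xL_k\subseteq L_{k+1}$ for every literal $x$. It is a module under multiplication by literals.

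Our first lemma compares two filtrations that are one step apart.

\begin{lemma}\label{lem:adjacent}
Let $L,L'$ be filtrations with $L_{k-1}\subseteq L'_k\subseteq L_k$ for all $k$. Then
\[
  \sum_{i\ne j}\bigl|\Delta_{ij}\bigl(\sz{xyL}-\sz{xyL'}\bigr)\bigr|\le4\bigl(\df(L)+\df(L')\bigr).
\]
\end{lemma}
\begin{proof}
Unprimed symbols refer to $L$ and primed symbols to $L'$. Negating both literals does not change $\Delta_{ij}$, and
\[
  \sz{\bar x\bar yL}-\sz{\bar x\bar yL'}=\theta^2\bigl(\sz L-\sz{L'+\ker\bar x\bar y}\bigr).
\]
Up to an error of $\sigma_{xy}$, the last size equals
\begin{equation}\label{eq:three}
  \sz{L'+K_x+K_y}=\sz{L'+I_x+K_y}+\sz{K_x}-\sz{I_x+K_x\cap(L'+K_y)} .
\end{equation}
For $v\in L_{k-1}$ we have $xv+\bar xv=v\in L'_k$. So $L'+I_x=L'+I_{\bar x}$, and the first term on the right is unaffected by negating $x$. The second term does not involve $y$.

Consider the third term. Let $Y'$ be the kernel of $\bar x\bar y$ on $L'$. If a vector of $K_x$ is the sum of $v'\in L'$ and a vector of $K_y$, then $v'\in Y'$. Hence
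\[
  K_x\cap(L'+K_y)=K_x\cap(Y'+K_y)\supseteq K_x\cap(K'_x+K'_y+K_y)=K'_x+K_x\cap K_y ,
\]
and the inclusion has codimension at most $\sigma'_{xy}$. Since $xK_y\subseteq I_x$, the inclusion
\[
  I_x+K'_x+K_x\cap K_y\supseteq I_x+K'_x+yK_x
\]
has codimension at most $\nu_{xy}$. Finally, $I_x+yK_x=I_x+\bar yK_x$, because every $v\in K_x$ satisfies $yv+\bar yv=xv$. So the third term in~\eqref{eq:three} is within $\sigma'_{xy}+\nu_{xy}$ of a quantity that is unaffected by negating $y$.

Applying $\Delta_{ij}$ thus leaves at most the sum of $\sigma_{xy}+\sigma'_{xy}+\nu_{xy}$ over the four pairs of literals.
\end{proof}

We can bound the defect of the following filtrations.

\begin{definition}[Tame filtrations]
Let $D$ be a positive integer. A filtration $L$ is \emph{$D$-tame} if it has the following two properties.
\begin{enumerate}
\item There are finitely many vectors $\gamma_t\in A$ and integers $s_t$ with $L_k=\sum_tF_{k-s_t}\gamma_t$ for all $k$. The entries of $\gamma_t$ have degree at most $D$, and its $b$th entry is zero unless $\abs{s(b)-s_t}\le D$.
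\item With $E:=\bigcup_kL_k$, we have $E\cap A_{k-D}\subseteq L_k$ for all $k$.
\end{enumerate}
\end{definition}

The first property implies $L_k\subseteq A_{k+2D}$. For an interval $J$ of length $\abs J$, define
\[
  \mass_J(s):=\sum_{b\in B}\bigl(1+\abs J\,\abs{s(b)}\bigr)\max_{\eps\in J}e^{-\eps s(b)} .
\]

\begin{restatable}[Defect inequality]{lemma}{defectlem}\label{lem:defect}
Let $L$ be a $D$-tame filtration and let $J\subseteq(0,1/D]$ be a closed interval. Then
\[
  \int_J\df(L)\,d\eps=O(D^2)\cdot\mass_J(s).
\]
\end{restatable}

The proof is in Section~\ref{sec:defect}. Call a $B\times B$ matrix over $R$ \emph{$D$-local} if its entries have degree at most $D$ and its $(b,b')$ entry is zero unless $\abs{s(b)-s(b')}\le D$. Such a matrix maps $A_k$ into $A_{k+2D}$. For a matrix $P$, we write $PA$ for the filtration $(PA_k)_k$.

\begin{corollary}\label{cor:conj}
Let $P=uP'u^{-1}$ be idempotent, where $P,P',u,u^{-1}$ are $D$-local. For every closed interval $J\subseteq(0,1/(8D)]$,
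\[
  \int_J\sum_{i\ne j}\bigl|\Delta_{ij}\bigl(\sz{xyPA}-\sz{xyP'A}\bigr)\bigr|\,d\eps=O(D^3)\cdot\mass_J(s).
\]
\end{corollary}
\begin{proof}
Let $L:=PA$ and $L':=uP'A$. As $u$ is invertible and commutes with literals, $\sz{xyL'}=\sz{xyP'A}$. Both filtrations have the image $E$ of $P$ as their union. They are generated by the columns of $P$ and of $uP'$, respectively. Every $v\in E\cap A_{k-2D}$ satisfies $v=Pv\in L_k$ and $v=uP'(u^{-1}v)\in L'_k$. So both are $2D$-tame, and consequently $L_{k-6D}\subseteq L'_k$ and $L'_{k-6D}\subseteq L_k$.

For $r=0,\ldots,6D$, the filtrations $(L_{k-r}+L'_k)_k$ lead from $L+L'$ to $L'$, and the filtrations $(L_k+L'_{k-r})_k$ lead from $L+L'$ to $L$. All of them are $8D$-tame, and consecutive ones satisfy the hypothesis of Lemma~\ref{lem:adjacent}. Apply Lemmas~\ref{lem:adjacent} and~\ref{lem:defect} to each of these $12D$ steps.
\end{proof}

\subsection{Weighted Hilbert functions}

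In this subsection $g$ is a Boolean function of degree at most $d$. The spaces $F_k$ and weights $\omega_k$ are always those for the number of variables at hand. Define
\[
  H_\eps(g):=(1-\theta)\sum_k\omega_k\dim(gF_k).
\]

\begin{claim}\label{claim:sandwich}
$\E[g]\le H_\eps(g)\le e^{\eps d}\E[g]$.
\end{claim}
\begin{proof}
Restriction to a Hamming ball of radius $k$ is a bijection from $F_k$ to the functions on that ball. Indeed, for the ball around $0$ the evaluation matrix of the monomials is unitriangular, and negating variables preserves $F_k$. Also $gF_k\subseteq F_{k+d}$. So for any center, $\dim(gF_k)$ is at least the number of ones of $g$ in the ball of radius $k$, and at most the number in the ball of radius $k+d$. Averaging over the center gives
\[
  \E[g]\binom n{\le k}\le\dim(gF_k)\le\E[g]\binom n{\le k+d}.
\]
The claim follows from $(1-\theta)\sum_k\omega_k\binom n{\le k}=1$.
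\end{proof}

Multiplying by $xy$ is the same as restricting to $x=y=1$. Also, the weight $\omega_{k+2}$ for $n$ variables is $q^2$ times the weight $\omega_k$ for $n-2$ variables. So for any matrix $P$,
\begin{equation}\label{eq:restrict}
  \sz{xyPA}=q^2\sum_k\omega_k\dim(P_{xy}A_k),
\end{equation}
where everything on the right is over the remaining $n-2$ variables.

\begin{lemma}\label{lem:top}
For every closed interval $J\subseteq(0,1/d]$ we have $\int_J\sum_{i\ne j}\abs{\Delta_{ij}H_\eps(g_{xy})}\,d\eps=O(d^2)$.
\end{lemma}
\begin{proof}
Take $A=R$ with shift $0$. The filtrations $L_k:=gF_k$ and $L'_k:=gF_{k-1}$ are $d$-tame because $g^2=g$. By~\eqref{eq:restrict}, $\sz{xyL}-\sz{xyL'}=q^2H_\eps(g_{xy})$. Now use Lemmas~\ref{lem:adjacent} and~\ref{lem:defect}.
\end{proof}

Next suppose that the variables of $g$ are split into a first and a second class. Consider the symmetric cone
\[
  C:=\{(r',r)\in\Z^2: 2r'+r\le0,\ r'+2r\le0\}=\{(r',r):r'\le-\psi(r)\},
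\]
where $\psi(r):=2r$ for $r\ge0$ and $\psi(r):=\lceil r/2\rceil$ for $r<0$. Let $F_{k_1,k_2}$ be the span of the multilinear monomials whose degrees in the two classes form a pair in $(k_1,k_2)+C$. For $\eps_1,\eps_2>0$ with ratio strictly between $1/2$ and $2$, define
\[
  G_{\eps_1,\eps_2}(g):=\frac1\Lambda\sum_{k_1,k_2\in\Z}\omega_{k_1}\omega'_{k_2}\dim(gF_{k_1,k_2}).
\]
Here $\omega$ is the weight for the first class at $\eps_1$, $\omega'$ is the weight for the second class at $\eps_2$, and
\begin{equation}\label{eq:Lambda}
  \Lambda:=\sum_{(r',r)\in C}e^{\eps_1r'+\eps_2r}=\frac1{1-e^{-\eps_1}}\sum_{r\in\Z}e^{\eps_2r-\eps_1\psi(r)}<\infty .
\end{equation}
The series converges for every $g$, since $G_{\eps_1,\eps_2}(1)=1$. The value of $G$ does not change if we negate variables, or if we exchange the two classes together with their parameters.

We will compare $G$ with $H$ using a standard way of conjugating idempotents.

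\begin{claim}\label{claim:split}
Let $P=P_0+P_1$ be an idempotent block matrix, where $P_0$ preserves the block index and $P_1$ raises it by exactly one. Then $u:=1+P_1P_0-P_0P_1$ has inverse $1-P_1P_0+P_0P_1$, and $P=uP_0u^{-1}$.
\end{claim}
\begin{proof}
Comparing blocks in $P^2=P$ gives $P_0^2=P_0$, $P_0P_1+P_1P_0=P_1$ and $P_1^2=0$. It follows that $P_0P_1P_0=0$ and $P_1P_0P_1=0$. So every product of two factors from $\{P_0P_1,P_1P_0\}$ vanishes. This gives the inverse, and also $Pu=P_0+P_1P_0=uP_0$.
\end{proof}

For an assignment $z$ to the second class, let $g_{xy,z}$ be the corresponding restriction of $g_{xy}$.

\begin{lemma}\label{lem:move}
Let $0<\eta\le1/(48d)$. Let $J\subseteq[\eta,1.5\eta]$ be a closed interval of length at least $\eta/5$, and let $\eps_2\in[\eta,1.5\eta]$. Then
\[
  \E_{\eps_1\in J}\ \sum_{i\ne j}\Bigl|\Delta_{ij}\Bigl(G_{\eps_1,\eps_2}(g_{xy})-\E_z\bigl[H_{\eps_1}(g_{xy,z})\bigr]\Bigr)\Bigr|=O(d^3\log d),
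\]
where $i,j$ range over the first class, and $\eps_1$ and $z$ are uniform.
\end{lemma}
\begin{proof}
Let $R$ be the ring of functions of the first class. The functions of all the variables form the space $A=R^B$, where $B$ consists of the subsets $T$ of the second class and $e_T$ is the monomial on $T$. For each $k_2\in\Z$ we use the shifts $s(T):=\psi(\abs T-k_2)$. Then $A_{k_1}=F_{k_1,k_2}$.

Let $P$ be the matrix of multiplication by $g$. It is idempotent, and its entries have degree at most $d$. Its $(T',T)$ entry is zero unless $T\subseteq T'$ and $\abs{T'}\le\abs T+d$. Its $(T,T)$ entry is $g_T$, the restriction of $g$ obtained by setting the second class to the indicator vector of $T$.

Let $\ell:=\lceil\log_2d\rceil$. For $0\le a\le\ell$, group the sets $T$ into blocks according to $\lfloor\abs T/2^a\rfloor$, and let $P^{(a)}$ be the block-diagonal part of $P$. Put $P^{(\ell+1)}:=P$. Since $P$ is triangular, each $P^{(a)}$ is idempotent, and $P^{(0)}$ is the diagonal of $P$. For every $a\le\ell$, the matrix $P^{(a+1)}-P^{(a)}$ raises $\lfloor\abs T/2^a\rfloor$ by exactly one. So Claim~\ref{claim:split} conjugates $P^{(a+1)}$ to $P^{(a)}$. As $\psi$ is $2$-Lipschitz, all the matrices involved are $4d$-local. By Corollary~\ref{cor:conj},
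\begin{equation}\label{eq:diag}
  \int_J\sum_{i\ne j}\bigl|\Delta_{ij}\bigl(\sz{xyPA}-\sz{xyP^{(0)}A}\bigr)\bigr|\,d\eps_1=O(d^3\log d)\cdot\mass_J(s).
\end{equation}

We now sum over $k_2$ with weights $\omega'_{k_2}$. Below, $q$ is taken at $\eps_1$. We have $\omega'_{k_2}=\omega'_{\abs T}e^{\eps_2r}$ for $r=\abs T-k_2$. So~\eqref{eq:restrict} and~\eqref{eq:Lambda} give
\begin{align*}
  \sum_{k_2}\omega'_{k_2}\sz{xyPA}&=q^2\Lambda\cdot G_{\eps_1,\eps_2}(g_{xy}),\\
  \sum_{k_2}\omega'_{k_2}\sz{xyP^{(0)}A}&=q^2\Lambda\cdot\sum_T\omega'_{\abs T}H_{\eps_1}(g_{xy,T}).
\end{align*}
For $\eps_1,\eps_2\in[\eta,1.5\eta]$ we have $\eps_2r-\eps_1\psi(r)\le-\eta\abs r/4$ for all $r$. Since $\sum_T\omega'_{\abs T}=1$,
\[
  \sum_{k_2}\omega'_{k_2}\mass_J(s)\le\sum_{r\in\Z}(1+\eta\abs r)e^{-\eta\abs r/4}=O(1/\eta).
\]
Keeping only the terms $r\ge0$ in~\eqref{eq:Lambda} shows that $\Lambda=\Omega(1/\eta^2)$. Hence $q^2\Lambda\abs J=\Omega(1/\eta)$, and~\eqref{eq:diag} yields the lemma with $z$ drawn from the distribution $T\mapsto\omega'_{\abs T}$.

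Finally, apply this to $g$ with a uniformly random subset of the second class negated, and average. The value of $G$ is unchanged and $z$ becomes uniform.
\end{proof}

\subsection{Proof of the Fourier bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $i\ne j$, put each of the other variables into one of the two classes, uniformly and independently. Let $z$ be a uniform assignment to the second class, and define
\[
  \alpha_{ij}(\eps):=\E\bigl[\Delta_{ij}H_\eps(f_{xy,z})\bigr],\qquad
  \beta_{ij}(\eps_1,\eps_2):=\E\bigl[\Delta_{ij}G_{\eps_1,\eps_2}(f_{xy})\bigr].
\]
Exchanging the classes shows that $\beta_{ij}(\eps_1,\eps_2)=\beta_{ij}(\eps_2,\eps_1)$.

We could equally well split all $n$ variables at random and condition on $i$ and $j$ landing in the first class. This event has probability $1/4$. So the bounds of Lemmas~\ref{lem:top} and~\ref{lem:move}, which hold for each fixed split, carry over to $\alpha$ and $\beta$ with a loss of a factor $4$.

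Let $\eta_r:=1.2^{-r}/(50d)$ for $r\ge0$, and let $\eps_r$ be independent and uniform in $[\eta_r,1.2\eta_r]$. Lemma~\ref{lem:top}, applied to the restrictions of $f$ by $z$, gives
\[
  \E\sum_{i\ne j}\abs{\alpha_{ij}(\eps_0)}=O(d^3).
\]
Both $\eps_r$ and $\eps_{r+1}$ lie in $[\eta_{r+1},1.5\eta_{r+1}]$. We apply Lemma~\ref{lem:move} twice, once with each of them as the first parameter, and use the symmetry of $\beta$:
\begin{align*}
  \E\sum_{i\ne j}\abs{\alpha_{ij}(\eps_r)-\alpha_{ij}(\eps_{r+1})}
  &\le\E\sum_{i\ne j}\Bigl(\abs{\alpha_{ij}(\eps_r)-\beta_{ij}(\eps_r,\eps_{r+1})}+\abs{\beta_{ij}(\eps_{r+1},\eps_r)-\alpha_{ij}(\eps_{r+1})}\Bigr)\\
  &=O(d^3\log d).
\end{align*}
Choose $t=O(\log n)$ with $d\eta_t\le n^{-2}$. By Claim~\ref{claim:sandwich}, $\abs{\alpha_{ij}(\eps_t)-4\hf_{\{i,j\}}}=O(n^{-2})$ for every pair. Adding up these bounds for $r=0,\ldots,t-1$ proves the theorem.
\end{proof}

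\section{Circuits and correlated coins}\label{sec:apps}

We start with the bound for circuits.

\circuitcor*

\begin{proof}
We use the following result of Razborov and Smolensky~\cite{Raz87,Smo87}. For every $\eta>0$ there is a random Boolean function $g$ of degree $O(p\log(S/\eta))^h$ over $\F_p$ that agrees with $f$ on each input with probability at least $1-\eta$. Take $\eta=n^{-2}$. Then $\abs{\hf_{\{i,j\}}}\le\E_g\abs{\hat g_{\{i,j\}}}+n^{-2}$, so $W_{1,2}[f]\le\E_g\bigl[W_{1,2}[g]\bigr]+1$. Now apply Theorem~\ref{thm:main}.
\end{proof}

The step from level-two bounds to Gaussians is due to~\cite{RT22,CHLT19}. We include the short proof by Gaussian interpolation, following Bansal and Sinha~\cite{BS21}.

\gausscor*

\begin{proof}
Both classes are closed under restrictions. So it suffices to bound the advantage by $\delta W$, where $W$ is the maximum of $W_{1,2}$ over the restrictions of $f$.

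Let $\tilde f(\mu):=\sum_S\hf_S\prod_{i\in S}\mu_i$, and fix $\mu\in[-\frac12,\frac12]^n$. Let $\rho$ be the random restriction that, independently for each $i$, leaves $x_i$ free with probability $1/2$ and otherwise fixes it so that $(-1)^{x_i}$ has mean $2\mu_i$. Then $\partial_i\partial_j\tilde f(\mu)=4\E_\rho[\widehat{f_\rho}(\{i,j\})]$. Therefore the function $\varphi(z):=\tilde f(\frac12\sin z_1,\ldots,\frac12\sin z_n)$ satisfies $\sum_{i<j}\abs{\partial_i\partial_j\varphi}\le W$ everywhere.

Let $Z'$ be independent of $Z$, with independent centered Gaussian coordinates of the same variances. Then $\E[\varphi(Z)]=\E[f(X)]$ and $\E[\varphi(Z')]=\E[f]$. Gaussian integration by parts gives
\[
  \E[\varphi(Z)]-\E[\varphi(Z')]=\int_0^1\sum_{i<j}\E[Z_iZ_j]\cdot\E\bigl[\partial_i\partial_j\varphi(\sqrt\tau Z+\sqrt{1-\tau}Z')\bigr]\,d\tau ,
\]
which is at most $\delta W$ in absolute value.
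\end{proof}

For Forrelation, let $n=2m$ with $m$ a power of two, and let $\mathsf H$ be the orthogonal $m\times m$ Hadamard matrix. Take $Z=(Y,\mathsf HY)$ for a standard Gaussian vector $Y$, so that $\delta=m^{-1/2}$. There is a one-query quantum algorithm~\cite{AA18} whose acceptance probability is
\[
  \frac12+\frac1{2m}\sum_{i,j}\mathsf H_{ij}(-1)^{X_i+X_{m+j}} .
\]
Here $\E[(-1)^{X_i+X_{m+j}}]=\sinh(\mathsf H_{ij})/(4e)$, so its advantage is at least $1/(8e)$. The same formula shows that the parity of two bits has advantage $\Omega(\delta)$. Hence the dependence on $\delta$ in Corollary~\ref{cor:gauss} is optimal.

\section{The defect inequality}\label{sec:defect}

It remains to prove Lemma~\ref{lem:defect}.

\defectlem*

We first prove an inequality about families of subspaces. We then pass from $L$ to a quotient in which the subspaces $I_x$ and $K_x$ form such families.

\subsection{Balanced families of subspaces}

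Let $\mathcal X$ be a finite family of subspaces of a finite-dimensional space $V$, with repetitions allowed. For a subspace $U$, put $\phi_{\mathcal X}(U):=\sum_{X\in\mathcal X}\dim(X\cap U)$. Note that $\phi_{\mathcal X}(V)-\phi_{\mathcal X}(U)$ is the total dimension of the images of the members of $\mathcal X$ in $V/U$. We call $\mathcal X$ \emph{$(\kappa,w)$-balanced} if every subspace $U$ satisfies
\[
  \phi_{\mathcal X}(U)\le(\kappa+w)\dim U
  \quad\text{and}\quad
  \phi_{\mathcal X}(V)-\phi_{\mathcal X}(U)\ge(\kappa-w)\dim(V/U).
\]

\begin{lemma}\label{lem:pair}
If $\mathcal X$ and $\mathcal Y$ are $(\kappa,w)$-balanced and $m=\dim V$, then
\[
  \sum_{X\in\mathcal X,\,Y\in\mathcal Y}\dim(X\cap Y)\le\kappa\bigl(\phi_{\mathcal X}(V)+\phi_{\mathcal Y}(V)\bigr)-\kappa^2m+3w^2m .
\]
\end{lemma}
\begin{proof}
Assume $m>0$ and write $\phi:=\phi_{\mathcal X}$. Build a chain $0=U_0\subsetneq\cdots\subsetneq U_t=V$ by choosing each $U_r\supsetneq U_{r-1}$ to maximize the slope $(\phi(U_r)-\phi(U_{r-1}))/\dim(U_r/U_{r-1})$. Call this slope $\kappa+\lambda_r$. The slopes are non-increasing, so balancedness gives $w\ge\lambda_1\ge\cdots\ge\lambda_t\ge-w$.

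The function $\phi$ is supermodular, that is, $\phi(U)+\phi(U')\le\phi(U+U')+\phi(U\cap U')$. So for every subspace $Y$,
\begin{align*}
  \phi(Y\cap U_r)-\phi(Y\cap U_{r-1})
  &\le\phi(Y\cap U_r+U_{r-1})-\phi(U_{r-1})\\
  &\le(\kappa+\lambda_r)\bigl(\dim(Y\cap U_r)-\dim(Y\cap U_{r-1})\bigr).
\end{align*}
Sum this over $r$ and over $Y\in\mathcal Y$, and put $c_r:=\phi_{\mathcal Y}(U_r)-\kappa\dim U_r$. Since $\sum_r\lambda_r\dim(U_r/U_{r-1})=\phi(V)-\kappa m$, we get
\[
  \sum_{X,Y}\dim(X\cap Y)\le\kappa\phi_{\mathcal Y}(V)+\kappa\bigl(\phi(V)-\kappa m\bigr)+\sum_{r=1}^t\lambda_r(c_r-c_{r-1}).
\]
The last sum equals $\sum_{r<t}(\lambda_r-\lambda_{r+1})c_r+\lambda_tc_t$. It is at most $3w^2m$, because $c_r\le wm$ for all $r$ and $\abs{c_t}\le wm$.
\end{proof}

\subsection{Passing to a quotient}

Fix a $D$-tame filtration $L$, with $E$, $\gamma_t$ and $s_t$ as in the definition. Put
\[
  N_k:=E\cap A_{k-D-3}\subseteq L_{k-3},\qquad Q:=L/N .
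\]
Only finitely many of the spaces $Q_k$ are nonzero.

\begin{claim}\label{claim:transfer}
$\df(L)\le\df(Q)$.
\end{claim}
\begin{proof}
Each of $\sigma_{xy}$ and $\nu_{xy}$ is the size of a quotient. We show that the quotient for $L$ injects into the one for $Q$. In this proof, $K_x$ and $K_y$ refer to $L$.

For $\sigma_{xy}$, let $v\in L_k$ satisfy $\bar x\bar yv=0$. Suppose $v\equiv v_1+v_2\pmod{N_k}$, where $v_1,v_2\in L_k$ and $\bar xv_1,\bar yv_2\in N_{k+1}$. Then $xv_1=v_1-\bar xv_1$ lies in $(K_x)_k$, and similarly $yv_2\in(K_y)_k$. The remainder $v':=v-xv_1-yv_2$ lies in $L_{k-2}$ and is killed by $\bar x\bar y$. So $v'=xv'+\bar xyv'\in(K_x+K_y)_k$, and hence $v\in(K_x+K_y)_k$.

For $\nu_{xy}$, let $v\in(K_x\cap K_y)_k$. Suppose $v=yv_1+xv_2+v_3$, where $v_1,v_2\in L_{k-1}$ and $\bar xv_1,\bar yv_2,v_3\in N_k$. Then
\[
  v=xyv=y(xv_1+xv_3)+x(yv_2).
\]
Here $xv_1+xv_3\in(K_x)_{k-1}$ and $yv_2\in(K_y)_{k-1}$. So $v\in(yK_x+xK_y)_k$.
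\end{proof}

From now on $I_x$, $K_x$, $\sigma_{xy}$ and $\nu_{xy}$ refer to $Q$. For submodules $U,U'\subseteq Q$, define the centered intersection size
\[
  \ip{U,U'}:=\sz{U\cap U'}-q\sz U-q\sz{U'}+q^2\sz Q .
\]
For $X,Y\in\{I,K\}$, let $\Sigma_{XY}:=\sum_{i\ne j}\E_{x,y}\ip{X_x,Y_y}$, with $x,y$ random as in the definition of the defect. Note that $\Sigma_{IK}=\Sigma_{KI}$.

\begin{claim}\label{claim:sigma}
$\df(Q)\le(1+2/\theta)\Sigma_{II}+(3/\theta)\Sigma_{KI}+4\Sigma_{KK}$.
\end{claim}
\begin{proof}
Apply~\eqref{eq:rank} to a submodule $U$ and to $Q$, and use $q(1+\theta)=\theta$. This gives
\begin{equation}\label{eq:key}
  \ip{I_x,U}+\theta\ip{K_{\bar x},U}=\sz{I_x\cap U}-\sz{xU}\ge0 .
\end{equation}
Taking $U=I_y$ shows that $-\Sigma_{KI}\le\Sigma_{II}/\theta$.

Next take $U=K_y$. We have $I_x\cap K_y=x\ker(x\bar y)$ and $xK_y=x(K_{\bar x}+K_y)$. Both $\ker(x\bar y)$ and $K_{\bar x}+K_y$ contain $\ker x$. Therefore
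\begin{equation}\label{eq:sig}
  \sz{I_x\cap K_y}-\sz{xK_y}=\theta\sigma_{\bar xy} .
\end{equation}
By~\eqref{eq:key}, the sum $\sigma:=\sum_{i\ne j}\E_{x,y}[\sigma_{xy}]$ thus equals $\Sigma_{KK}+\Sigma_{KI}/\theta$.

Using~\eqref{eq:sig} twice,
\begin{align*}
  \nu_{xy}&\le\sz{K_x\cap K_y}-\sz{K_x\cap I_y+I_x\cap K_y}+\sigma_{x\bar y}+\sigma_{\bar xy}\\
  &=\ip{K_x,K_y}-\ip{K_x,I_y}-\ip{I_x,K_y}+\ip{I_x,I_y}+\sigma_{x\bar y}+\sigma_{\bar xy},
\end{align*}
where the equality holds because $K_x\cap I_y$ and $I_x\cap K_y$ intersect in $I_x\cap I_y$. So $\df(Q)\le\Sigma_{KK}-2\Sigma_{KI}+\Sigma_{II}+3\sigma$, and the claim follows.
\end{proof}

\subsection{The quotient is balanced}

Fix a choice $\ell=(\ell_1,\ldots,\ell_n)$ of one literal for each variable, and write $\ell^S:=\prod_{i\in S}\ell_i$. We describe $Q_k$ in two ways.

First, $Q_k$ embeds in $A_{k+2D}/A_{k-D-3}$. This space has the basis $\ell^Se_b$ with $k-D-3<\abs S+s(b)\le k+2D$. We call the pairs $(S,b)$ \emph{coordinates}.

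Second, $Q_k$ is spanned by the classes of the vectors $\ell^S\gamma_t$ with $k-3D-2\le\abs S+s_t\le k$. We call these \emph{generators}. Smaller values of $\abs S+s_t$ are not needed, as they give vectors in $N_k$.

To keep track of the shifts, we define a decreasing chain of submodules $T_s\subseteq Q$ for $s\in\Z$.
\begin{itemize}
\item For $s\ge1$, $T_s$ is spanned at each level by the generators with $s_t-D\ge s$.
\item For $s\le0$, $T_s$ consists of the vectors supported on coordinates with $s(b)\ge s$.
\end{itemize}
These submodules do not depend on $\ell$. For every $s$, the submodule $T_s$ contains all generators with $s_t-D\ge s$, and is supported on coordinates with $s(b)\ge s$.

Fix a negative integer $s_0$ smaller than every $s(b)$ and every $s_t-D$, so that $T_{s_0}=Q$. Put $w:=4D+2$. In the next claim all submodules are taken at a single level $k$.

\begin{claim}\label{claim:balanced}
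Let $X\in\{I,K\}$ and $\kappa:=k-s_0$. The family $\mathcal X$ consisting of $X_{\ell_1},\ldots,X_{\ell_n}$ and the $T_s$ with $s>s_0$ is $(\kappa,w)$-balanced in $Q_k$. Moreover,
\begin{align*}
  \phi_{\mathcal X}(T_s)&\ge(\kappa-w)\dim T_s&&\text{for }s\ge1,\\
  \phi_{\mathcal X}(Q_k)-\phi_{\mathcal X}(T_s)&\le(\kappa+w)\dim(Q_k/T_s)&&\text{for }s\le0.
\end{align*}
\end{claim}
\begin{proof}
A generator $\ell^S\gamma_t$ lies in $I_{\ell_i}\subseteq K_{\ell_i}$ for each $i\in S$, and in $T_s$ for each $s\le s_t-D$. So it lies in at least $\abs S+s_t-D-s_0\ge\kappa-w$ members of $\mathcal X$. Every quotient $Q_k/U$ has a basis of generators, and so does $T_s$ for $s\ge1$. This gives both lower bounds.

For the upper bounds, we first show that $K_{\ell_i}$ is supported on the coordinates $(S,b)$ with $i\in S$. Let $v\in L_k$ satisfy $\bar\ell_iv\in N_{k+1}$. Write $v=v_0+\ell_iv_1$, where $v_0$ and $v_1$ do not depend on $x_i$. Then $\bar\ell_iv_0=\bar\ell_iv\in A_{k-D-2}$, and so $v_0\in A_{k-D-3}$, as required.

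It follows that each coordinate $(S,b)$ occurs in the support of at most $\abs S+s(b)-s_0\le\kappa+w$ members of $\mathcal X$. Given a subspace $U$, choose $\dim U$ coordinates on which $U$ projects injectively. For any member of $\mathcal X$, the dimension of its intersection with $U$ is at most the number of chosen coordinates in its support. Hence $\phi_{\mathcal X}(U)\le(\kappa+w)\dim U$.

For $s\le0$, the space $Q_k/T_s$ embeds in the span of the coordinates with $s(b)<s$. The same argument, applied to the images of the members of $\mathcal X$ in this space, gives the last bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:defect}]
Let $m_{k,s}:=\dim(T_s/T_{s+1})_k$. For $X\in\{I,K\}$, define
\[
  \rho^X_{k,s}:=\E_\ell\sum_{i=1}^n\dim\Bigl(\frac{X_{\ell_i}\cap T_s}{X_{\ell_i}\cap T_{s+1}}\Bigr)_k-(k-s)m_{k,s},
\]
where $\ell$ is uniform. Neither $m$ nor $\rho^X$ depends on $\eps$. For an array $c$, we write $[c]:=\sum_{k,s}\omega_kc_{k,s}$, which is a finite sum for the arrays below. Put
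\[
  \xi_{k,s}:=k-s-qn,\qquad M:=[\,\abs sm\,],
\]
and note that $[m]=\sz Q$.

\paragraph{Bounding $\rho$.}
For $s\ge s_0$, we have at level $k$ that $\sum_{s'\ge s}\rho^X_{k,s'}=\E_\ell[\phi_{\mathcal X}(T_s)]-\kappa\dim T_s$. So Claim~\ref{claim:balanced} shows that $\abs{\sum_{s'}\rho^X_{k,s'}}\le w\dim Q_k$, and that
\[
  \Bigl|\sum_{s'\ge s}\rho^X_{k,s'}\Bigr|\le w\dim(T_s)_k\quad(s\ge1),\qquad
  \Bigl|\sum_{s'<s}\rho^X_{k,s'}\Bigr|\le w\dim(Q/T_s)_k\quad(s\le0).
\]
Summing over $s$ and $k$, we obtain
\begin{equation}\label{eq:rho}
  \abs{[\rho^X]}\le w\sz Q,\qquad\abs{[s\rho^X]}\le wM .
\end{equation}

\paragraph{Bounding $\xi m$.}
By~\eqref{eq:rank} and the inclusion $xT_s\subseteq I_x\cap T_s$,
\[
  (1-q)\sz{I_x\cap T_s}+q\sz{K_{\bar x}\cap T_s}\ge q\sz{T_s},
\]
with equality for $s=s_0$. Sum this over the variables and average over their literals. With $c:=\xi m+(1-q)\rho^I+q\rho^K$, the result is that $\sum_k\omega_k\sum_{s'\ge s}c_{k,s'}\ge0$, again with equality for $s=s_0$. Hence $[c]=0$ and $[sc]\ge0$. By~\eqref{eq:rho},
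\begin{equation}\label{eq:xi}
  \abs{[\xi m]}\le w\sz Q,\qquad[s\xi m]\ge-wM .
\end{equation}

\paragraph{Bounding $\Sigma_{XY}$.}
Let $X,Y\in\{I,K\}$. Apply Lemma~\ref{lem:pair} to the corresponding families from Claim~\ref{claim:balanced}, and average over $\ell$. The pairs that involve some $T_s$ contribute exactly
\[
  \sum_s\Bigl((s-s_0)\bigl(2(k-s)m_{k,s}+\rho^X_{k,s}+\rho^Y_{k,s}\bigr)+(s-s_0)^2m_{k,s}\Bigr)
\]
to the left side. Subtracting them leaves
\[
  \E_\ell\sum_{i,j}\dim(X_{\ell_i}\cap Y_{\ell_j})_k\le\sum_s\Bigl((k-s)^2m_{k,s}+(k-s)(\rho^X_{k,s}+\rho^Y_{k,s})\Bigr)+3w^2\dim Q_k .
\]
Since $I_{\ell_i}\subseteq X_{\ell_i}\cap Y_{\ell_i}$, the terms with $i=j$ add up to at least $\sum_s(k-s)m_{k,s}-w\dim Q_k$. We remove them, add the centering terms in $\ip{\cdot,\cdot}$, and sum over $k$ with weights $\omega_k$. Using~\eqref{eq:rho} and $q\le1/2$, we get
\begin{equation}\label{eq:Sigma}
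  \Sigma_{XY}\le\Bigl[\bigl(\xi^2-(1-2q)\xi-q(1-q)n\bigr)m+\xi(\rho^X+\rho^Y)\Bigr]+(3w^2+2w)\sz Q .
\end{equation}

Most of the right side is a derivative. Let $\Phi:=[\xi m+\rho^X+\rho^Y]$ and $\partial:=-d/d\eps$. We have $\partial\omega_k=(\xi+s)\omega_k$ and $\partial\xi=-q(1-q)n$. So the bracket in~\eqref{eq:Sigma} equals
\[
  \partial\Phi-[s(\xi m+\rho^X+\rho^Y)]-(1-2q)[\xi m].
\]
By~\eqref{eq:rho} and~\eqref{eq:xi},
\begin{equation}\label{eq:final}
  \Sigma_{XY}\le\partial\Phi+3wM+(3w^2+3w)\sz Q,\qquad\abs\Phi\le3w\sz Q .
\end{equation}

\paragraph{Integrating.}
For each $b$, the coordinates $(S,b)$ over all levels have total weight $\theta^{s(b)}\sum_{j=-D-2}^{2D}\theta^{-j}$. This is $O(D)\theta^{s(b)}$, because $\eps\le1/D$. Also $M=\sum_{s\ge1}\sz{T_s}+\sum_{s\le0}\sz{Q/T_s}$. Here $T_s$ embeds in the coordinates with $s(b)\ge s$, and for $s\le0$ the quotient $Q/T_s$ embeds in those with $s(b)<s$. Therefore
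\[
  \sz Q=O(D)\sum_b\theta^{s(b)},\qquad M=O(D)\sum_b\abs{s(b)}\theta^{s(b)} .
\]
The three coefficients in Claim~\ref{claim:sigma} are positive, and they and their derivatives are $O(1)$ on $J$. Combine Claims~\ref{claim:transfer} and~\ref{claim:sigma} with~\eqref{eq:final}, and integrate the terms $\partial\Phi$ by parts. Since $\abs Jw=O(1)$, this gives
\[
  \int_J\df(L)\,d\eps\le O(w)\Bigl(\max_J\sz Q+\abs J\max_JM\Bigr)=O(D^2)\cdot\mass_J(s).\qedhere
\]
\end{proof}

\begin{thebibliography}{CHLT19}

\bibitem[AA18]{AA18}
Scott Aaronson and Andris Ambainis.
\newblock Forrelation: a problem that optimally separates quantum from classical computing.
\newblock {\em SIAM J. Comput.}, 47(3):982--1038, 2018.

\bibitem[BDL26]{BDL26}
Farzan Byramji, Yogesh Dahiya, and Shachar Lovett.
\newblock Tight correlation bound for Majority.
\newblock arXiv:2612.09371, 2026.

\bibitem[BIJ$^+$21]{BIJ21}
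Jaros{\l}aw B{\l}asiok, Peter Ivanov, Yaonan Jin, Chin~Ho Lee, Rocco~A. Servedio, and Emanuele Viola.
\newblock Fourier growth of structured $\F_2$-polynomials and applications.
\newblock In {\em RANDOM}, 2021.

\bibitem[Bog79]{Bog79}
Fedor~A. Bogomolov.
\newblock Holomorphic tensors and vector bundles on projective varieties.
\newblock {\em Math. USSR Izvestiya}, 13(3):499--555, 1979.

\bibitem[BS21]{BS21}
Nikhil Bansal and Makrand Sinha.
\newblock $k$-Forrelation optimally separates quantum and classical query complexity.
\newblock In {\em STOC}, 2021.

\bibitem[BSVZ24]{BSVZ24}
Lars Becker, Joseph Slote, Alexander Volberg, and Haonan Zhang.
\newblock Fourier growth of degree 2 polynomials.
\newblock Preprint, 2024.

\bibitem[CHHL19]{CHHL19}
Eshan Chattopadhyay, Pooya Hatami, Kaave Hosseini, and Shachar Lovett.
\newblock Pseudorandom generators from polarizing random walks.
\newblock {\em Theory Comput.}, 15, 2019.

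\bibitem[CHL$^+$26]{CHL26}
Eshan Chattopadhyay, Pooya Hatami, Chin~Ho Lee, Shachar Lovett, Avishay Tal, and Emanuele Viola.
\newblock Exponential correlation bounds for polynomials.
\newblock arXiv:2609.28839, 2026.

\bibitem[CHLT19]{CHLT19}
Eshan Chattopadhyay, Pooya Hatami, Shachar Lovett, and Avishay Tal.
\newblock Pseudorandom generators from the second Fourier level and applications to AC0 with parity gates.
\newblock In {\em ITCS}, 2019.

\bibitem[HN75]{HN75}
G\"unter Harder and M.~S. Narasimhan.
\newblock On the cohomology groups of moduli spaces of vector bundles on curves.
\newblock {\em Math. Ann.}, 212:215--248, 1975.

\bibitem[Lee19]{Lee19}
Chin~Ho Lee.
\newblock Fourier bounds and pseudorandom generators for product tests.
\newblock In {\em CCC}, 2019.

\bibitem[Raz87]{Raz87}
Alexander~A. Razborov.
\newblock Lower bounds on the size of bounded depth circuits over a complete basis with logical addition.
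\newblock {\em Math. Notes}, 41(4):333--338, 1987.

\bibitem[RT22]{RT22}
Ran Raz and Avishay Tal.
\newblock Oracle separation of BQP and PH.
\newblock {\em J. ACM}, 69(4), 2022.

\bibitem[Smo87]{Smo87}
Roman Smolensky.
\newblock Algebraic methods in the theory of lower bounds for Boolean circuit complexity.
\newblock In {\em STOC}, 1987.

\bibitem[Smo93]{Smo93}
Roman Smolensky.
\newblock On representations by low-degree polynomials.
\newblock In {\em FOCS}, 1993.

\bibitem[Tal17]{Tal17}
Avishay Tal.
\newblock Tight bounds on the Fourier spectrum of AC0.
\newblock In {\em CCC}, 2017.

\bibitem[Vio21]{Vio21}
Emanuele Viola.
\newblock Fourier conjectures, correlation bounds, and Majority.
\newblock In {\em ICALP}, 2021.

\end{thebibliography}

\end{document}
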